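\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Par}{\par\vspace{0.125in}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dif}{dif}

\titleformat{\section}[block]{\normalfont\Large\bfseries}{Part\ \thesection:}{4pt}{}
\titleformat{\subsection}{\normalfont\large\bfseries}{\thesubsection}{4pt}{}

\begin{document}
\title{Hypereuclidean Manifolds and Finite Asymptotic Dimension}
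\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Riemannian $n$-manifold is \textit{hypereuclidean}, in the sense of M.~Gromov, if it admits a proper Lipschitz map of nonzero degree to $\R^n$. Gromov asked whether the universal cover of every closed aspherical manifold has this property. When the fundamental group has finite asymptotic dimension, A.~Dranishnikov proved that the product of the universal cover with some Euclidean space does. We show that no Euclidean factor is needed, and that the degree can be taken to be one. One step of the proof adapts the device by which C.~Tirel obtained the null condition for products of groups. The proof also determines, for uniformly contractible complexes of bounded geometry and finite asymptotic dimension, exactly which compactly supported cohomology classes come from the Higson corona.
\end{abstract}
\maketitle

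\section{Introduction}

\subsection{Preliminaries}

Hypereuclidean manifolds were singled out by Gromov \cite{gromov86}, following his work with Lawson on scalar curvature \cite{gl}, as the manifolds which are at least as large as Euclidean space. Up to a radial rescaling, a proper Lipschitz map to $\R^n$ assigns a direction in $S^{n-1}$ to each distant point, in such a way that sets of bounded size look small from far away. This last requirement is the null condition from Bestvina's definition of a $\mathcal Z$-structure \cite{bestvina}. We begin with the definitions, and with the results from homotopy theory that we will use.
\Par
\textbf{Convention:} Complexes are simplicial and have ordered vertices. Cup products of cochains are given by the Alexander--Whitney formula. The complex called $X$ carries the path metric $d$ in which every simplex is regular with unit edges. Manifolds have no boundary. Coefficients are integers unless stated otherwise.

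\begin{definition}
An infinite connected complex $X$ is \textbf{admissible} if:
\begin{itemize}
\item[(i)] it has bounded geometry: the number of simplices containing a vertex is bounded;
\item[(ii)] it is uniformly contractible: for each $R$ there is an $R'$ such that every ball $B(x,R)$ contracts in $B(x,R')$.
\end{itemize}
A Riemannian manifold is admissible if it is bi-Lipschitz homeomorphic to an admissible complex.
\end{definition}

An admissible complex is finite dimensional, proper, and contractible. The number of simplices meeting a ball is bounded in terms of the radius. The universal cover of a closed aspherical Riemannian manifold of positive dimension is admissible, as one sees by lifting a smooth triangulation.

\begin{definition}(Gromov \cite{gromov93})
We write $\asdim X\leq N$ if for every $L$ there is an open cover of $X$ by sets of uniformly bounded diameter such that each point lies in at most $N+1$ members and each ball of radius $L$ lies in some member. If there is such an $N$, then $X$ has \textbf{finite asymptotic dimension}.
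\end{definition}

This is a quasi-isometry invariant, so for the universal cover of a finite complex it depends only on the fundamental group.

\begin{definition}
A subcomplex $A\subseteq X$ is \textbf{cofinite} if it contains all but finitely many simplices. A map $F$ from $A$ to a compact metric space satisfies the \textbf{null condition} if, for every $R$,
\[
\diam F(B(x,R))\longrightarrow 0\quad\text{as }x\to\infty .
\]
A real cochain on $A$ \textbf{vanishes at infinity} if, for each $\epsilon>0$, its absolute value exceeds $\epsilon$ on only finitely many simplices.
\end{definition}

When we say that a map to a polyhedron satisfies the null condition, we include the requirement that its image lie in a finite subcomplex. If a group acts properly, cocompactly, and isometrically on $X$, the condition says that $F$ sends the translates of any compact set to a null sequence.

\begin{fact}(See \cite{roe})\label{higson}
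A map from a cofinite subcomplex of $X$ to a compact metric space satisfies the null condition if and only if it extends continuously over the Higson corona $\nu X$.
\end{fact}

For cofinite $A$, let $\delta^*$ denote the composition $H^m(A)\to H^{m+1}(X,A)\to H^{m+1}_c(X)$. It is compatible with shrinking $A$. For a compactification $X\cup Z$, we also write $\delta^*$ for the connecting map $\check H^m(Z)\to H_c^{m+1}(X)$. Suppose that $F:A\to Y$ extends continuously over $Z$, and call the restriction of the extension $F_Z:Z\to Y$. By naturality,
\begin{equation}\label{natural}
\delta^*\circ F_Z^*=\delta^*\circ F^* .
\end{equation}

From now on, $m\geq1$, and $Y$ is either the sphere $S^m$ or a polyhedron of type $K(\Z,m)$. We fix an integral singular cocycle $u$ representing a generator of $H^m(Y)$, and use it to identify $\pi_m(Y)$ with $\Z$. The \textbf{even case} is the one in which $Y=S^m$ and $m$ is even.

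A map $g$ from a complex $K$ to $Y$ assigns to each $k$-simplex $\sigma$ a singular simplex $g_\sigma:\Delta^k\to Y$. Singular cochains pull back by the rule $(g^*u)(\sigma)=u(g_\sigma)$, and this rule respects coboundaries and cup products. Since $Y$ is a simple space, base points may be ignored in what follows.

\begin{fact}(See Chapter VI of \cite{hu})\label{difference}
Let $k\geq1$. Singular $k$-simplices $\alpha,\beta$ in $Y$ which agree on $\partial\Delta^k$ together define a map of a sphere, whose class we denote by $\dif(\alpha,\beta)\in\pi_k(Y)$.
\begin{itemize}
\item[(i)] We have $\dif(\alpha,\beta)+\dif(\beta,\beta')=\dif(\alpha,\beta')$. Moreover, $\dif(\alpha,\beta)=0$ if and only if $\alpha$ and $\beta$ are homotopic rel boundary.
\item[(ii)] If $k=m$, then $\dif(\alpha,\beta)=u(\alpha)-u(\beta)$.
\item[(iii)] Given $g:K\to Y$ and $a\in C^{k-1}(K;\pi_k(Y))$, there is a map $g'$, homotopic to $g$ and equal to $g$ on $K^{(k-1)}$, such that $\dif(g'_\sigma,g_\sigma)=\delta a(\sigma)$ for every $k$-simplex $\sigma$.
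\end{itemize}
\end{fact}

\begin{theorem}(Serre \cite{serre})\label{serre}
The group $\pi_k(S^m)$ is finite unless $k=m$, or $m$ is even and $k=2m-1$. For even $m$, the Hopf invariant $H:\pi_{2m-1}(S^m)\to\Z$ has finite kernel, and its image contains $2\Z$.
\end{theorem}

In the even case we also fix an integral singular cochain $w$ on $S^m$ with $\delta w=u\cup u$.

\begin{lemma}\label{hopf}
In the even case, with a suitable sign convention for $H$, any two singular $(2m-1)$-simplices $\alpha,\beta$ with the same boundary satisfy
\[
H(\dif(\alpha,\beta))=w(\alpha)-w(\beta).
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union of two copies of $\Delta^{2m-1}$ along their boundaries, and let $h:\Sigma\to S^m$ be given by $\alpha$ and $\beta$. Choose a cochain $a$ on $\Sigma$ with $\delta a=h^*u$. By Steenrod's formula \cite{steenrod}, $H(h)$ is, up to a universal sign, the value of the cocycle $h^*w-a\cup h^*u$ on the fundamental cycle. That cycle is the difference of the two top simplices. Since $m\geq2$, the value of $a\cup h^*u$ on a top simplex is computed from proper faces, so it is the same on both.
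\end{proof}

\subsection{Examples}

Gromov's question is whether the universal cover of a closed aspherical manifold is always hypereuclidean. Its cohomological counterpart is Weinberger's conjecture that
\[
\delta^*:\check H^{k-1}(\nu X;\mathbb Q)\to H^k_c(X;\mathbb Q)
\]
is onto when $X$ is the universal cover of a finite aspherical complex. See \cite{gromov86,roe,survey} for both problems and their relation to the Novikov conjecture. The following examples summarize earlier work.

\begin{example}
If $X$ is a complete simply connected manifold of nonpositive curvature, the inverse of the exponential map is a proper $1$-Lipschitz map of degree one.
\end{example}

\begin{example}
Suppose the fundamental group of a closed aspherical $n$-manifold admits a $\mathcal Z$-structure. Its boundary has dimension $n-1$ and the cohomology of $S^{n-1}$ \cite{bestvina}, so it admits a map of degree one to $S^{n-1}$. An extension of that map to a neighborhood of the boundary satisfies the null condition, and the universal cover is hypereuclidean. Constructions of $\mathcal Z$-structures depend on special features of the group, such as a product decomposition \cite{tirel}, a semidirect product decomposition \cite{ghp}, or a coarse form of nonpositive curvature \cite{dms}.
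\end{example}

\begin{example}
Dranishnikov, Ferry, and Weinberger \cite{dfw03} construct uniformly contractible Riemannian metrics on Euclidean space which admit no proper Lipschitz map of degree one to the standard metric. So uniform contractibility alone is not enough for our main theorem.
\end{example}

\begin{example}\label{fad}
Hyperbolic groups, polycyclic groups, Coxeter groups, and arithmetic groups have finite asymptotic dimension. The class is closed under subgroups, extensions, amalgamated products, and HNN extensions, and it contains the groups hyperbolic relative to its members (see \cite{bd}). It also contains the mapping class groups \cite{bbf}. Yu \cite{yu} proved the Novikov conjecture for the groups in this class which have a finite classifying space.

For the questions above, the closest earlier results known to us are the following two.

\begin{theorem}(Dranishnikov \cite{dranishnikov})\label{stable}
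If $X$ is the universal cover of a closed aspherical manifold whose fundamental group has finite asymptotic dimension, then $X\times\R^k$ is hypereuclidean for some $k$.
\end{theorem}

\begin{theorem}(Dranishnikov--Ferry--Weinberger \cite{dfw08})
If $X$ is the universal cover of a finite aspherical complex and has finite asymptotic dimension, then its Higson compactification is mod $p$ acyclic for every prime $p$.
\end{theorem}
\end{example}

\subsection{Statement of Main Results}

To our knowledge, it has remained open whether one can take $k=0$ in Theorem \ref{stable}. We prove that one can, and that no group action is needed.
\Par
\noindent\textbf{Theorem \ref{main}} \textit{Every admissible Riemannian $n$-manifold of finite asymptotic dimension admits a proper Lipschitz map of degree one to $\R^n$.}
\Par
This answers Gromov's question for all closed aspherical manifolds whose fundamental groups have finite asymptotic dimension. We do not settle the question for other groups.
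\Par
One step of the proof, the passage between scales, adapts a device from Tirel's construction of a $\mathcal Z$-structure on a direct product \cite[Part 3]{tirel}. There the product of two compactifications fails the null condition. Tirel repairs it by replacing distance with a proper function $p$, built to vary little on translates of a compact set and to keep pace with a given homotopy. The position of a point along a line of the join $\partial X\ast\partial Y$ is then read off from such functions.

We have no product decomposition, but finite asymptotic dimension supplies maps $\psi_0,\psi_1,\ldots$ from $X$ to coarser and coarser complexes. We connect consecutive maps along join lines, obtaining a homotopy $\psi_t$, and evaluate it at $t=p(x)$ for a function $p$ of Tirel's kind. This produces a map of $X$ whose oscillation tends to zero at infinity.

The remaining task is to map all of the coarse complexes to $S^{n-1}$ with a single modulus of continuity. This is done in Part 2. By Serre's theorem, only two of the relevant homotopy groups are infinite, and we control these by rounding real cochains. The use of finite homotopy groups to obtain uniform bounds goes back to Calder and Siegel \cite{cs}, and it appears in \cite{dfw08}. Rounding is a standard tool of quantitative topology; see \cite{cdmw} and Manin's shadowing principle \cite{manin}. The real cochain that we round comes from a flow to infinity, an idea related to the work of Block and Weinberger \cite{bw}.
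\Par
The same argument applies in every degree, and to complexes which are not manifolds.
\Par
\noindent\textbf{Theorem \ref{criterion}} \textit{Let $X$ be an admissible complex of finite asymptotic dimension, and let $a$ be a finitely supported integral cocycle of degree $k\geq2$. Then $[a]$ lies in the image of $\delta^*:\check H^{k-1}(\nu X)\to H_c^k(X)$ if and only if $a=\delta b$ for some real cochain $b$ which vanishes at infinity.}
\Par
In Part 4 we deduce that the closed manifolds above are enlargeable, and that they satisfy Weinberger's conjecture with integer coefficients.

\section{Finite Maps on the Complex of All Simplices}

\noindent Throughout this part, $X$ is an admissible complex of dimension $n$. Asymptotic dimension plays no role yet.

\begin{definition}
Let $E$ be the complex whose simplices are all the nonempty finite sets of vertices of $X$. It has the weak topology, and it contains $X$ as a subcomplex. The diameter of a simplex of $E$ is the diameter in $X$ of its vertex set.
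\begin{itemize}
\item[(i)] A property holds for \textbf{almost all} simplices if, for each $s$, it fails for only finitely many simplices of diameter at most $s$.
\item[(ii)] A subcomplex of $E$ is \textbf{ample} if it contains almost all simplices.
\item[(iii)] A real cochain $c$ on an ample subcomplex \textbf{decays} if, for each $\epsilon>0$, we have $|c(\sigma)|<\epsilon$ for almost all $\sigma$ of its degree.
\end{itemize}
\end{definition}

A simplex is a face of only finitely many simplices of diameter at most $s$. Hence, if a property holds for almost all simplices, then the simplices all of whose faces have the property form an ample subcomplex. We use this without further comment. For example, a decaying cochain is bounded on some ample subcomplex. Note also that finite intersections of ample subcomplexes are ample, and that cup products of decaying cochains decay.

\begin{definition}
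A homomorphism $T$ between integral chain groups of $E$ is \textbf{controlled} if for each $s$ there is a $C$ with the following property. Whenever $\diam\sigma\leq s$, the chain $T\sigma$ has $\ell^1$-norm at most $C$, and all of its vertices lie within $C$ of the vertices of $\sigma$.
\end{definition}

If $c$ decays and $T$ is controlled, then $c\circ T$ is defined on almost all simplices and decays. Indeed, if $\sigma$ is far away and has diameter at most $s$, then $c(T\sigma)$ is a sum of at most $C$ values of $\pm c$ on distant simplices of diameter at most $s+2C$.

\begin{lemma}\label{retraction}
There is a cellular retraction $r:E\to X$ such that:
\begin{itemize}
\item[(i)] $r(\sigma)$ lies in a neighborhood of the vertices of $\sigma$ whose radius depends only on $\diam\sigma$;
\item[(ii)] the chain map $r_\#$ is controlled;
\item[(iii)] $\mathrm{id}-r_\#=\partial D+D\partial$ for a controlled chain homotopy $D$.
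\end{itemize}
\end{lemma}

\begin{proof}
Put $r=\mathrm{id}$ on $X$, and extend by induction on skeleta. We arrange that $r$ is simplicial with respect to compatible triangulations of the simplices $\sigma$. We also arrange that the number of simplices in the triangulation of $\sigma$, and the radius in (i), are bounded in terms of $\dim\sigma$ and $\diam\sigma$.

Let $\sigma$ be a simplex not in $X$, and suppose that $r$ is defined on $\partial\sigma$. By admissibility, $r|_{\partial\sigma}$ is null-homotopic in a subcomplex $L\subseteq X$ whose diameter and number of simplices are bounded in terms of $\dim\sigma$ and $\diam\sigma$. By relative simplicial approximation \cite{zeeman}, it extends to a simplicial map into $L$ from a triangulation of $\sigma$ which extends that of $\partial\sigma$.

For given bounds on $\dim\sigma$ and $\diam\sigma$, only finitely many simplicial maps $\partial\sigma\to L$ occur, up to isomorphism. A homeomorphism between the boundaries of two balls extends to the balls, so we may use the same extension for all isomorphic maps. This completes the induction. Since $\dim\sigma$ is itself bounded in terms of $\diam\sigma$, we obtain (i) and (ii).

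For (iii), put $D=0$ on vertices. Inductively, $\sigma-r_\#\sigma-D\partial\sigma$ is a cycle. Let $D\sigma$ be the cone on this cycle from the first vertex of $\sigma$. Coning does not increase the $\ell^1$-norm and adds only that vertex, so $D$ is controlled.
\end{proof}

\begin{lemma}\label{vanishing}
Let $z$ be a real cocycle of degree $k\geq n$ on an ample subcomplex. Then $z$ is a coboundary on a smaller ample subcomplex. If $k>n$ and $z$ decays, then on such a subcomplex it is the coboundary of a decaying cochain.
\end{lemma}

\begin{proof}
For almost all $k$-simplices $\sigma$, the chains $r_\#\sigma$, $D\sigma$, and $D\partial\sigma$ lie in the domain of $z$. For these, Lemma \ref{retraction}(iii) gives
\[
z(\sigma)=z(r_\#\sigma)+z(D\partial\sigma).
\]
If $k>n$, then $r_\#\sigma=0$. So $z=\delta(z\circ D)$, and $z\circ D$ decays if $z$ does.

If $k=n$, restrict $z$ to the simplices of $X$ in its domain, and extend it by zero to all of $X$. The result is a cocycle for dimension reasons. It equals $\delta y$ for some $y$, because $X$ is contractible. Then $z=\delta(y\circ r_\#+z\circ D)$ on almost all simplices.
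\end{proof}

\begin{definition}
A map $g$ from a complex $K$ to $Y$ is \textbf{finite} if, for each $k$, only finitely many different singular simplices $g_\sigma$ with $\dim\sigma=k$ occur.
\end{definition}

We write points of $E$ in barycentric coordinates, and denote the $\ell^1$-distance between them by $\|\xi-\eta\|$.

\begin{lemma}\label{uniform}
If $K\subseteq E$ and $g:K\to Y$ is finite, then $g$ maps each skeleton $K^{(k)}$ into a finite subcomplex, and it is uniformly continuous on $K^{(k)}$ for the $\ell^1$-distance.
\end{lemma}

\begin{proof}
The finitely many singular simplices of dimension at most $k$ which occur have compact images and a common modulus of continuity. Let $\xi,\eta\in K^{(k)}$, with $\theta=\|\xi-\eta\|<2$. Their coordinatewise minimum has norm $1-\theta/2$. Normalize it to obtain a point $\zeta$. Then $\zeta$ lies in the smallest simplex containing $\xi$ and in the smallest simplex containing $\eta$, and it is within $\theta$ of both points. Apply the common modulus in each of the two simplices.
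\end{proof}

\begin{definition}
Let $A\subseteq X$ be cofinite. A map $f:A\to Y$ has \textbf{vanishing flux} if the real cohomology class of $f^*u$ is represented by a cocycle on $A$ which vanishes at infinity.
\end{definition}

\begin{proposition}\label{finite}
Let $f:A\to Y$ have vanishing flux. In the even case, assume that $n\leq 2m-1$. Then there is an ample subcomplex $K$ with $r(K)\subseteq A$ on which $f\circ r$ is homotopic to a finite map.
\end{proposition}

\begin{proof}
By Lemma \ref{retraction}(i), there is an ample $K$ with $r(K)\subseteq A$. Put $g=f\circ r:K\to Y$. Let $b$ be a cocycle as in the definition of vanishing flux, and put $c=b\circ r_\#$. By Lemma \ref{retraction}(ii), $c$ is a decaying cocycle, and it represents the real class of $g^*u$.

In the even case, $c\cup c$ is a decaying cocycle of degree $2m>n$, so Lemma \ref{vanishing} applies to it. After shrinking $K$, we may therefore assume that
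\begin{equation}\label{data}
c\text{ is bounded and, in the even case, }c\cup c=\delta e\text{ with }e\text{ bounded.}
\end{equation}

We make $g$ finite one skeleton at a time. To begin, homotope $g$ so that all vertices go to one point. Suppose now that $k\geq1$ and that $g$ is finite on $K^{(k-1)}$. Then the maps $g_\sigma$ with $\dim\sigma=k$ have only finitely many different restrictions to $\partial\Delta^k$.

Suppose that these $g_\sigma$ fall into finitely many homotopy classes rel boundary. Choose one representative of each class. By homotopy extension, $g$ is homotopic rel $K^{(k-1)}$ to a map whose $k$-simplices are all among the representatives, and this map is finite on $K^{(k)}$.

By Fact \ref{difference}(i), the supposition holds whenever $\pi_k(Y)$ is finite. By Theorem \ref{serre}, there are at most two other values of $k$. They are handled by the following claims.

\begin{claim}
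When $k=m$, we can homotope $g$, without changing its final values on $K^{(m-1)}$, so that $g^*u=c+\delta s$ with $s$ bounded. The $m$-simplices $g_\sigma$ then fall into finitely many classes rel boundary.
\end{claim}

\noindent\textit{Proof.} Write $g^*u=c+\delta s_0$, where $s_0$ is a real cochain, and let $\lfloor s_0\rfloor$ be its integer part. Apply Fact \ref{difference}(iii) with $a=-\lfloor s_0\rfloor$. By Fact \ref{difference}(ii), the new map satisfies
\begin{equation}\label{first}
g^*u=c+\delta s,\qquad\text{where } s=s_0-\lfloor s_0\rfloor\text{ takes values in }[0,1).
\end{equation}
Thus $g^*u$ is bounded and integral, so it takes finitely many values. By Fact \ref{difference}(i) and (ii), the class of $g_\sigma$ is determined by its boundary and by $u(g_\sigma)$. This proves the claim.
\Par
Replacing $m$-simplices by representatives of their classes does not change $g^*u$, and later steps do not change $g$ on $K^{(m)}$. So \eqref{first} remains true from now on.

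\begin{claim}
In the even case, when $k=2m-1$, we can pass to a smaller ample subcomplex and homotope $g$, without changing its final values on the $(k-1)$-skeleton, so that the $k$-simplices $g_\sigma$ fall into finitely many classes rel boundary.
\end{claim}

\noindent\textit{Proof.} Put $z=g^*u$ and
\[
e'=e+s\cup z+c\cup s .
\]
This cochain is bounded, by \eqref{data} and \eqref{first}. Since $m$ is even and $\delta s=z-c$,
\[
\delta e'=c\cup c+(z-c)\cup z+c\cup(z-c)=z\cup z=\delta(g^*w).
\]
Hence $g^*w-e'$ is a real cocycle of degree $2m-1\geq n$. By Lemma \ref{vanishing}, after shrinking $K$ we have $g^*w=e'+\delta t$ for some real cochain $t$.

Choose $\gamma\in\pi_{2m-1}(S^m)$ with $H(\gamma)=2$, and apply Fact \ref{difference}(iii) with $a=-\lfloor t/2\rfloor\gamma$. By Lemma \ref{hopf}, the new map satisfies
\[
g^*w=e'+\delta\bigl(t-2\lfloor t/2\rfloor\bigr).
\]
So $g^*w$ is bounded and integral, and it takes finitely many values. Since $H$ has finite kernel, Lemma \ref{hopf} shows that simplices with a given boundary and a given value of $w$ fall into finitely many classes. This proves the claim.
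\Par
The subcomplex $K$ is shrunk at most once during the induction. For $k>2m$, the homotopy used at step $k$ is stationary on $K^{(k-1)}$. The homotopies can therefore be concatenated to a single homotopy, which ends at a finite map.
\end{proof}

\section{The Null Condition on Admissible Complexes and Manifolds}

\noindent Suppose from this point on that $X$ is an admissible complex of dimension $n$ with $\asdim X\leq N<\infty$. The following example indicates how Proposition \ref{finite} will be used.

\begin{example}
Outside the unit disk in the complex plane, the map $f(z)=e^{i|z|}z/|z|$ to $S^1$ has degree one but fails the null condition. One might try to repair it by first mapping the plane, with small Lipschitz constant, to the nerve of a coarse cover, and then applying $f\circ r$. This does not help. If $r$ sends edges to nearly straight paths, a radial edge of length $L$ is wound about $L/2\pi$ times around the circle, which cancels the gain.

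With a finite map in place of $f\circ r$, all edges are treated alike, whatever their length. Each cover then gives a map of small oscillation outside a compact set. What remains is to pass from each cover to the next slowly enough.
\end{example}

The next lemma is a variant of Tirel's construction of the function $p$ in \cite[Part 3]{tirel}. Condition $(\dagger)$ controls its variation, and $(\dagger\dagger)$ will let it keep pace with a homotopy.

\begin{lemma}\label{p}
Given compact sets $C_0,C_1,\ldots$ in $X$, there is a proper $1$-Lipschitz map $p:X\to[0,\infty)$ such that:
\begin{itemize}
\item[$(\dagger)$] for each $R$, $\diam p(B(x,R))\to0$ as $x\to\infty$;
\item[$(\dagger\dagger)$] for each integer $j\geq0$, if $p(x)>j$, then $x\notin C_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x_0\in X$. Choose radii $R_j$ with $C_j\subseteq B(x_0,R_j)$ and $R_{j+1}\geq R_j+j+1$. Let $p$ be the function of $d(x,x_0)$ which is zero up to $R_0$, equals $j$ at $R_j$, and is linear between consecutive radii. Beyond $R_j$, its slope is at most $1/(j+1)$.
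\end{proof}

\begin{lemma}\label{psi}
For each integer $j\geq0$ there are a map $\psi_j:X\to E^{(N)}$ and a number $s_j$ such that:
\begin{itemize}
\item[(i)] every vertex at which $\psi_j(x)$ has a nonzero coordinate lies within $s_j$ of $x$;
\item[(ii)] $\|\psi_j(x)-\psi_j(x')\|\leq d(x,x')/(j+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a cover $\mathcal U$ as in the definition of asymptotic dimension, with $L=4(N+1)(j+1)$. For $U\in\mathcal U$, put $\lambda_U(x)=d(x,X\backslash U)$, and choose a vertex $v_U$ within distance $1$ of $U$. Define
\[
\psi_j(x)=\frac{\sum_U\lambda_U(x)\,v_U}{\sum_U\lambda_U(x)} .
\]
Property (i) holds because the members of $\mathcal U$ are uniformly bounded. The vector $\lambda(x)$ has at most $N+1$ nonzero entries, and its $\ell^1$-norm is at least $L$. Also $\|\lambda(x)-\lambda(x')\|\leq2(N+1)d(x,x')$. The normalized vectors therefore differ by at most $4(N+1)d(x,x')/L$, which gives (ii). By (i), each bounded set is mapped into a finite subcomplex, so $\psi_j$ is continuous in the weak topology.
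\end{proof}

\begin{proposition}\label{null}
Let $f:A\to Y$ have vanishing flux. In the even case, assume that $n\leq2m-1$. Then, on a smaller cofinite subcomplex, $f$ is homotopic to a map $F$ which satisfies the null condition.
\end{proposition}

\begin{proof}
Let $g:K\to Y$ be the finite map given by Proposition \ref{finite}. We may assume that $1\leq s_0\leq s_1\leq\cdots$ in Lemma \ref{psi}. Connect consecutive maps $\psi_j$ along join lines:
\[
\psi_t=(j+1-t)\,\psi_j+(t-j)\,\psi_{j+1},\qquad j\leq t\leq j+1 .
\]
Each $\psi_t$ maps into $E^{(2N+1)}$. For $t,t'>0$,
\begin{equation}\label{speed}
\|\psi_t(x)-\psi_{t'}(x')\|\leq \frac{d(x,x')}{t}+2|t-t'| .
\end{equation}

Let $\sigma_j(x)$ be the simplex of $E$ consisting of all vertices within $s_{j+1}$ of $x$. Its diameter is at most $2s_{j+1}$. Since $K$ is ample, there is a compact set $C_j$ such that $\sigma_j(x)\subseteq K$ whenever $x\notin C_j$. Let $p$ be given by Lemma \ref{p} for these sets. Let $A'\subseteq A$ be a cofinite subcomplex on which $p>0$, and define
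\[
\Psi(x)=\psi_{p(x)}(x),\qquad x\in A' .
\]

\begin{claim}
The map $\Psi$ takes values in $K$, and it is homotopic in $K$ to the inclusion of $A'$.
\end{claim}

\noindent\textit{Proof.} Suppose that $j<p(x)\leq j+1$. The points $x$, $\psi_j(x)$, and $\psi_{j+1}(x)$ all lie in $\sigma_j(x)$. By $(\dagger\dagger)$, this simplex lies in $K$. Hence so does the segment from $x$ to $\Psi(x)$. The straight-line homotopy is continuous, since it carries each bounded set within a finite subcomplex.
\Par
Put $F=g\circ\Psi$. On $A'$, the claim gives $F\simeq g\simeq f\circ r=f$. By \eqref{speed},
\[
\|\Psi(x)-\Psi(x')\|\leq\frac{d(x,x')}{p(x)}+2|p(x)-p(x')| .
\]
If $d(x,x')\leq R$ and $x\to\infty$, the first term tends to zero because $p$ is proper, and the second tends to zero by $(\dagger)$. Since $\Psi$ takes values in the single skeleton $K^{(2N+1)}$, Lemma \ref{uniform} shows that $F$ satisfies the null condition.
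\end{proof}

We now specialize to manifolds. Suppose that $X$ is an $n$-manifold, with $n\geq2$. It is contractible, so we may orient its $n$-simplices coherently. Each $(n-1)$-simplex is a face of exactly two of them. Fix an $n$-simplex $\sigma_0$, and let $\chi$ be the cochain equal to $1$ on $\sigma_0$ and $0$ elsewhere. Then $[\chi]$ generates $H^n_c(X)\cong\Z$.

\begin{lemma}\label{flow}
There is a real $(n-1)$-cochain $b$ on $X$ which vanishes at infinity and satisfies $\delta b=\chi$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the dual graph. Its vertices are the $n$-simplices of $X$, and its edges are the $(n-1)$-simplices. A cochain $b$ with $\delta b=\chi$ is the same thing as a unit flow in $\Gamma$ from $\sigma_0$ to infinity.

For a finite set $S$ of vertices of $\Gamma$, let $\partial S$ be the set of edges with exactly one end in $S$. This is the support of the boundary of the chain $[S]=\sum_{\sigma\in S}\sigma$. Since $X$ is contractible and $n$-dimensional, it carries no nonzero $n$-cycle. In particular, $\partial S$ is nonempty when $S$ is.

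\begin{claim}\label{iso}
The cardinality $|S|$ is bounded in terms of $|\partial S|$.
\end{claim}

\noindent\textit{Proof.} Suppose that $|\partial S|\leq k$. Split the cycle $\partial[S]$ according to the connected components of its support in $X$. There are at most $k$ pieces. Each is a cycle of positive dimension, with diameter at most $k$. By admissibility, each bounds an $n$-chain involving a number of simplices which is bounded in terms of $k$. The sum of these chains has the same boundary as $[S]$, so it equals $[S]$. This proves the claim.
\Par
Let $\mathcal S$ be the family of finite connected vertex sets of $\Gamma$ which contain $\sigma_0$. Give each edge $\tau$ the capacity
\[
\kappa(\tau)=\max\left\{\frac1{|\partial S|}\ :\ S\in\mathcal S,\ \tau\in\partial S\right\},
\]
with $\kappa(\tau)=0$ if there is no such $S$. By Claim \ref{iso} and local finiteness, only finitely many $S\in\mathcal S$ have $|\partial S|\leq k$. So $\kappa$ vanishes at infinity.

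For $S\in\mathcal S$, the total capacity of $\partial S$ is at least $1$. The same holds for any finite $S$ containing $\sigma_0$, because $\partial S$ contains the boundary of the component of $\sigma_0$ in $S$.

Now take a finite vertex set containing $\sigma_0$, and identify all other vertices to a single sink. By the max-flow min-cut theorem, there is a unit flow from $\sigma_0$ to the sink whose absolute value is at most $\kappa$ on every edge. Let the finite sets exhaust $\Gamma$, and pass to a pointwise convergent subsequence. The limit $b$ satisfies $\delta b=\chi$ and $|b|\leq\kappa$.
\end{proof}

\begin{proposition}\label{sphere}
There are a cofinite subcomplex $A\subseteq X$ and a map $F:A\to S^{n-1}$ which satisfies the null condition and has $\delta^*[F^*u]=[\chi]$.
\end{proposition}

\begin{proof}
Put $m=n-1$ and $A_0=X\backslash\operatorname{int}\sigma_0$. By excision, $H^*(A_0,\partial\sigma_0)\cong H^*(X,\sigma_0)=0$ with any coefficients. By obstruction theory, a homeomorphism $\partial\sigma_0\to S^m$ extends to a map $f:A_0\to S^m$. We choose the homeomorphism so that $f^*u$ takes the value $1$ on $\partial\sigma_0$. Then $\delta^*[f^*u]=[\chi]$.

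The cochain $b$ of Lemma \ref{flow} restricts to a cocycle on $A_0$, and it also takes the value $1$ on $\partial\sigma_0$. Since $H^m(A_0;\R)\cong H^m(\partial\sigma_0;\R)$, it represents the real class of $f^*u$. So $f$ has vanishing flux.

In the even case $n\geq3$, and therefore $n\leq 2n-3=2m-1$. Proposition \ref{null} now provides $F$.
\end{proof}

\begin{theorem}\label{main}
Every admissible Riemannian $n$-manifold of finite asymptotic dimension admits a proper Lipschitz map of degree one to $\R^n$.
\end{theorem}

\begin{proof}
If $n=1$, the manifold is isometric to $\R$. Otherwise we replace it by an admissible complex $X$, and take $F:A\to S^{n-1}\subseteq\R^n$ from Proposition \ref{sphere}.

Choose compact sets $C_j$ such that, for $x\notin C_j$, the closed unit ball about $x$ lies in $A$, and its image under $F$ has diameter at most $1/(j+1)$. Apply Lemma \ref{p} to these sets, and call the resulting function $q$. For a vertex $v$, put
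\[
\Phi(v)=\begin{cases} q(v)F(v)&\text{if }q(v)>0,\\ 0&\text{if }q(v)=0.\end{cases}
\]
Extend $\Phi$ affinely over the simplices of $X$.

Let $v,v'$ be adjacent vertices, with $q(v)\geq q(v')$. If $q(v)=0$, then $\Phi(v)=\Phi(v')$. Otherwise $j<q(v)\leq j+1$ for some $j\geq0$. Then $v\notin C_j$ by $(\dagger\dagger)$, so
\[
|\Phi(v)-\Phi(v')|\leq q(v)\,|F(v)-F(v')|+|q(v)-q(v')|\leq2 .
\]
Thus $\Phi$ has a uniform Lipschitz constant on the simplices of $X$. Since $d$ is a path metric, $\Phi$ is Lipschitz.

Suppose that $q(x)>1$, so that $x\notin C_1$. Each vertex $v$ of a simplex containing $x$ satisfies $|F(v)-F(x)|\leq\frac12$ and $q(v)\geq q(x)-1$. Hence
\[
\langle\Phi(x),F(x)\rangle\geq\frac{q(x)-1}{2}.
\]
It follows that $\Phi$ is proper. It also follows that, on a cofinite subcomplex, the straight-line homotopy from $\Phi$ to $F$ misses the origin. By naturality of $\delta^*$, the map $\Phi^*$ carries a generator of $H^n_c(\R^n)$ to $\delta^*[F^*u]=[\chi]$. With the appropriate orientation of $\R^n$, the degree of $\Phi$ is one.
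\end{proof}

We finish this part by returning to a general admissible complex.

\begin{theorem}\label{criterion}
Let $X$ be an admissible complex of finite asymptotic dimension, and let $a$ be a finitely supported integral cocycle of degree $k\geq2$. Then $[a]$ lies in the image of $\delta^*:\check H^{k-1}(\nu X)\to H_c^k(X)$ if and only if $a=\delta b$ for some real cochain $b$ which vanishes at infinity.
\end{theorem}

\begin{proof}
Put $m=k-1$ and $Y=K(\Z,m)$.

Suppose that $b$ exists. Since $X$ is contractible, $a=\delta y$ for an integral cochain $y$, and the cocycle $b-y$ is a real coboundary. Let $A$ be a cofinite subcomplex on which $a$ is zero. Then $y$ restricts to a cocycle on $A$, and $\delta^*[y]=[a]$. Choose $f:A\to Y$ with $[f^*u]=[y]$. The cocycle $b|_A$ shows that $f$ has vanishing flux. Proposition \ref{null} replaces $f$ by a map satisfying the null condition. By Fact \ref{higson} and \eqref{natural}, $[a]$ comes from $\nu X$.

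Conversely, suppose that $[a]$ comes from a class in $\check H^m(\nu X)$. Represent that class by a map from $\nu X$ to a finite subcomplex $P\subseteq Y$. The map extends to a neighborhood of $\nu X$ in the Higson compactification. This gives a cofinite $A$ and a map $F:A\to P$ which satisfies the null condition and has $\delta^*[F^*u]=[a]$.

Embed $P$ in a Euclidean space as a retract of an open set $O$. Choose a closed $m$-form $\omega$ on $O$ representing the pullback of $[u]$. Let $F'$ be affine on simplices and agree with $F$ on vertices. By the null condition, after shrinking $A$ the map $F'$ is homotopic to $F$ within a compact subset of $O$. Define
\[
b_0(\sigma)=\int_{F'_\sigma}\omega
\]
for $m$-simplices $\sigma$ of $A$, and let $b_0$ be zero on the other $m$-simplices of $X$.

Since $m\geq1$ and the diameters of the simplices $F'(\sigma)$ tend to zero, $b_0$ vanishes at infinity. On $A$ it is a cocycle representing the real class of $F^*u$. So $\delta b_0$ is finitely supported and represents $[a]$ in $H^k_c(X;\R)$. Hence $a=\delta(b_0+b_1)$ for some finitely supported $b_1$.
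\end{proof}

\section{Applications and Open Questions}

Theorem \ref{main} applies to every closed aspherical manifold whose fundamental group is among those of Example \ref{fad}. Its first consequence is enlargeability, in the sense of Gromov and Lawson \cite{gl}.

\begin{corollary}
Let $M$ be a closed aspherical Riemannian $n$-manifold, $n\geq1$, whose fundamental group has finite asymptotic dimension. Then $\widetilde M$ is hypereuclidean. For every $\epsilon>0$ there is an $\epsilon$-Lipschitz map $\widetilde M\to S^n$ of degree one which is constant outside a compact set. If $\pi_1(M)$ is residually finite, then some finite orientable cover of $M$ also admits an $\epsilon$-Lipschitz map of degree one to $S^n$.
\end{corollary}

\begin{proof}
Compose the map of Theorem \ref{main} with a map $\R^n\to S^n$ of degree one which is constant outside a large ball and has a sufficiently small Lipschitz constant. In the residually finite case, a compact neighborhood of the support embeds in a finite orientable cover. Extend the map over that cover by the constant value.
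\end{proof}

\begin{corollary}\label{acyclic}
Let $X$ be an admissible $n$-manifold of finite asymptotic dimension, with $n\geq2$. Then $X$ has a metrizable, \v Cech-acyclic compactification $\widehat X=X\cup S^{n-1}$ in which, for each $R$, the diameter of $B(x,R)$ tends to zero as $x\to\infty$. Moreover, $\delta^*:\check H^{k-1}(\nu X)\to H^k_c(X)$ is onto for every $k$. In particular, Weinberger's conjecture holds for $X$ with integer coefficients.
\end{corollary}

\begin{proof}
Extend the map $F$ of Proposition \ref{sphere} to a map from $X$ to the closed unit ball $B^n$. Let $\widehat X$ be the closure of its graph in $X^+\times B^n$, where $X^+$ is the one-point compactification. Since $\delta^*[F^*u]\neq0$, the map $F$ is onto $S^{n-1}$ on every cofinite subcomplex of $A$. So the remainder is $S^{n-1}$. The statement about balls is the null condition.

By Poincar\'e duality, $H_c^k(X)=0$ for $k\neq n$. By \eqref{natural}, $\delta^*:H^{n-1}(S^{n-1})\to H^n_c(X)$ is an isomorphism. The exact sequence of the pair now shows that $\widehat X$ is acyclic. The statement about $\nu X$ follows from Fact \ref{higson} and \eqref{natural}.
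\end{proof}

\begin{remark}
Corollary \ref{acyclic} cannot be strengthened to say that $S^{n-1}$ is a $\mathcal Z$-set in an absolute retract $\widehat X$. For $n\geq3$, that would make $X$ simply connected at infinity. This fails for Davis's manifolds \cite{davis}, whose fundamental groups are subgroups of Coxeter groups.
\end{remark}

For complexes which are not manifolds, two Euclidean directions always suffice.

\begin{corollary}
If $X$ is an admissible complex of finite asymptotic dimension, then
\[
\delta^*:\check H^{k-1}(\nu(X\times\R^2))\to H^k_c(X\times\R^2)
\]
is onto for every $k$.
\end{corollary}

\begin{proof}
Triangulate $\R^2$ periodically, and give $X\times\R^2$ the ordered product triangulation. This complex is admissible and has finite asymptotic dimension. Let $\chi=\delta b$ on $\R^2$ be as in Lemma \ref{flow}. By the K\"unneth formula, every compactly supported class on the product is represented by a cross product $a\times\chi$, where $a$ is a finitely supported cocycle on $X$. We have $a\times\chi=\pm\delta(a\times b)$, and $a\times b$ vanishes at infinity. Apply Theorem \ref{criterion}.
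\end{proof}

The following questions remain.
\Par
(1) Does Theorem \ref{main} hold under a weaker hypothesis, such as finite decomposition complexity or property A? Part 2 applies unchanged. The difficulty is that Proposition \ref{null} needs $\Psi$ to take values in a single skeleton.
\Par
(2) If $G$ is the fundamental group of a closed aspherical manifold and has finite asymptotic dimension, does $G\times\Z^k$ admit a $\mathcal Z$-structure for some $k$?
\Par
(3) For which groups with a finite classifying space does every finitely supported cocycle of degree at least two on the universal cover have a primitive which vanishes at infinity?

\end{document}
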